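\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem*{restateone}{Theorem \ref{thm:main}}
\newtheorem*{restatetwo}{Theorem \ref{thm:transfer} (Formal Version)}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\Simplex}{\textsc{Simplex}}
\newcommand{\Transfer}{\textsc{Transfer}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{A Transfer Theorem and a Polynomial-Time Algorithm\\ for Total Variation Fixed Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
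We give a deterministic algorithm that finds an $\eps$-fixed point of any map $f\colon\Delta_n\to\Delta_n$ on the probability simplex that is nonexpansive in total variation distance. It uses $\operatorname{poly}(n,\log(1/\eps))$ queries and arithmetic operations.

Polynomial-time algorithms for $\ell_1$-nonexpansive maps were recently obtained by Chen and Daskalakis~\cite{CD26} and by Fan and Kim~\cite{FK26}. Both work on the cube, where a single coordinate can be moved while the others stay in place. The simplex has no such moves, and it is not a nonexpansive retract of the cube. The cube is a special case of our result.

The main step is a transfer theorem. It shows how to move mass from one set of coordinates to another until a prescribed small amount of residual has been absorbed, while keeping the residuals on each side nearly level. The amount absorbed bounds the error made by treating each side as a cube, and this lets us nest two cube-like procedures.
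\end{abstract}

\section{Introduction}

Let $\Delta_n=\{x\in\R^n_{\ge0}:\sum_kx_k=1\}$ be the set of probability distributions on $n$ states. A map $f\colon\Delta_n\to\Delta_n$ is \emph{nonexpansive in total variation} if $\norm{f(x)-f(x')}_1\le\norm{x-x'}_1$ for all $x,x'\in\Delta_n$. The basic example is one step of a Markov chain, $f(x)=xP$, whose fixed points are found by linear algebra. In a \emph{nonlinear} Markov chain~\cite{Kol10} the transition matrix depends on the current distribution, so $f(x)=xP(x)$. This map is nonexpansive, for instance, if for some $\alpha$ any two rows of $P(x)$ are within $\ell_1$-distance $2(1-\alpha)$ and every row is an $\alpha$-Lipschitz function of $x$. Conditions of this kind are standard in the ergodic theory of such chains~\cite{But14}. The fixed points are the stationary distributions, and iteration may approach them very slowly.

We study the problem $\Simplex(\eps,n)$ of finding an \emph{$\eps$-fixed point}, that is, an $x\in\Delta_n$ with $\norm{f(x)-x}_1\le\eps$, when $f$ is given by an oracle. As in~\cite{CD26}, we work with real arithmetic. A query, an arithmetic operation and a comparison each take one unit of time, and we do not track bit lengths.

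\head{Prior work on nonexpansive fixed points.}
Iterating a damped version of $f$ takes $O((1/\eps)\log(1/\eps))$ queries in any norm. Running time polynomial in the dimension and in $\log(1/\eps)$ was long known only for the Euclidean norm~\cite{STW93,HKS99}. On the cube, polynomial \emph{query} bounds were proved for $\ell_\infty$ by Chen, Li and Yannakakis~\cite{CLY25} and for every $\ell_p$ by Haslebacher, Lill, Schnider and Weber~\cite{HLSW25}. The running time for $\ell_\infty$ was then brought down to subexponential~\cite{FH26}, quasipolynomial~\cite{SF26} and polynomial~\cite{Ope26}. Daskalakis, Farina and Zhang~\cite{DFZ26} gave a polynomial-time algorithm for even $p$. Most recently, Chen and Daskalakis~\cite{CD26} did so for $p=1$, and Fan and Kim~\cite{FK26} for every fixed finite $p$.

The algorithm of~\cite{DFZ26} works on general convex domains, but those of~\cite{CD26,FK26} are confined to the cube. In the Euclidean norm the domain hardly matters, since one can compose $f$ with a nonexpansive projection. In $\ell_1$ this fails already for the simplex. The origin is at distance $1$ from every vertex $e_k$, so a nonexpansive retraction of $[0,1]^n$ onto $\Delta_n$ would send it to a point $x$ with $\norm{x-e_k}_1=2(1-x_k)\le1$ for all $k$. No such point exists when $n\ge3$. These results therefore leave the total variation problem open, and we know of no earlier algorithm for it that is subexponential in $n+\log(1/\eps)$.

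\head{Our first contribution.}
We show that the problem can be solved in polynomial time.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm for $\Simplex(\eps,n)$ with query and time complexity $\operatorname{poly}(n,\log(1/\eps))$.
\end{theorem}

If $f$ contracts distances by a factor $1-\eta$, then an $\eta\eps$-fixed point is within $\eps$ of the unique fixed point. So the latter can be approximated in time $\operatorname{poly}(n,\log(1/\eps),\log(1/\eta))$.

Theorem~\ref{thm:main} contains the $\ell_1$ problem on the cube. The map $\iota(z)=(z,\one-z)/d$ embeds $[0,1]^d$ in $\Delta_{2d}$ and multiplies distances by $2/d$. It has a $(d/2)$-Lipschitz left inverse $\varrho$, which clips $(\one+d(p-q))/2$ to the cube at a point $(p,q)\in\Delta_{2d}$. If $\phi$ is nonexpansive on the cube, then $\iota\circ\phi\circ\varrho$ is nonexpansive on $\Delta_{2d}$, and $\varrho$ sends its $\eps$-fixed points to $(d\eps/2)$-fixed points of $\phi$. We make no attempt to optimize the degree of our polynomial, and arbitrary convex domains in $\ell_1$ remain open.

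\head{Our second contribution.}
Theorem~\ref{thm:main} is proved by repeating one operation. Split the coordinates into a set $S$ where the residual $f(x)-x$ is nonnegative and a set $T$ where it is negative, and move mass from $T$ to $S$. The total residual on $S$ can only go down. We call its decrease the \emph{loss}. The loss may stay negligible over a distance that is exponentially larger than the residual, and the difficulty is to get across such a stretch.

\begin{theorem}[Informal]\label{thm:transfer}
Given $\delta>0$, one can find in polynomial time a transfer from $T$ to $S$ with loss $\Theta(\delta)$ such that, on each side, every coordinate that has moved has nearly the largest residual of that side, up to $\delta$ times a polynomial.
\end{theorem}

Several tools in the proof come from earlier work. Distributions that satisfy a fixed-point condition on average were introduced in~\cite{ZAFS24}. Concentrating such a distribution in a cell of small weight and then reweighting the cell, in the manner of Clarkson~\cite{Cla95}, is the scheme of both~\cite{CD26} and~\cite{FK26}. Moving mass between opposite faces of a cell until the rear face is nearly empty is from~\cite[Section~4]{FK26}. Answering each query on one block of coordinates by solving a problem on the other block is the pattern of the decomposition theorems of Chen, Li and Yannakakis~\cite{CLY26a,CLY26b}, which concern product domains. Adding regularizers of geometrically growing strength is Allen-Zhu's recursive regularization~\cite{All18}.

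The new ingredients are the use of the loss to bound the interaction between the two sides, and a way of holding the loss near $\delta$ even though all other quantities are known only up to errors much larger than $\delta$. Apart from standard facts such as Kakutani's theorem, the proof is self-contained.

\section{Preliminaries}

For a vector $v$ and a set $H$ of coordinates, $v_H$ is the restriction of $v$ to $H$, and $v(H)=\sum_{k\in H}v_k$. Inequalities between vectors hold coordinatewise. We write $v^+$ and $v^-$ for the positive and negative parts, so $v=v^+-v^-$. Lipschitz constants refer to the $\ell_1$-norm. We say that $H$ \emph{separates $x$ from $x'$} if $x_k\ge x'_k$ for all $k\in H$ and $x_k\le x'_k$ for all $k\notin H$.

Let $S$ and $T$ be disjoint nonempty sets with $|S|+|T|\le n$. A \emph{transfer} is a point of the cone
\[
\K=\big\{x\in\R_{\ge0}^{S\cup T}:x(S)=x(T)\big\},
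\]
and its \emph{level} is $\ell(x)=x(S)=x(T)$. One should think of $x_k$ as the mass added to $k$ when $k\in S$, and as the mass taken from $k$ when $k\in T$.

\begin{definition}[Transfer system]\label{def:system}
A \emph{transfer system} with parameters $B,\gamma>0$ is a $B$-Lipschitz map $F\colon\K\to\R^{S\cup T}$, together with a \emph{loss} $\Lambda\colon\K\to\R$, such that for all $x,x'\in\K$:
\begin{enumerate}
\item[(T1)] $\Lambda(x)=F(0)(S)-F(x)(S)=F(0)(T)-F(x)(T)$;
\item[(T2)] $\big(F(x)-F(x')\big)(H)\le\Lambda(x')-\Lambda(x)$ whenever $H\subseteq S\cup T$ separates $x$ from $x'$;
\item[(T3)] $\Lambda(x)\ge\gamma\,\ell(x)$.
\end{enumerate}
\end{definition}

The definition is symmetric in $S$ and $T$. The loss is $B$-Lipschitz and nonnegative. It is also \emph{monotone}: if $x\ge x'$, then (T1) and (T2) with $H=S\cup T$ give $\Lambda(x)\ge\Lambda(x')$.

Given $\sigma>0$ and $w\in\R^{S\cup T}$, the \emph{regularized field} is $G(x)=F(x)-\sigma(x-w)$. The \emph{gap} of $x$ on the side $U\in\{S,T\}$ is
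\[
\gap_U(x)=\max_{k\in U}G_k(x)-\min_{k\in U:\,x_k>0}G_k(x),
\]
with $\gap_U(0)=0$.

\begin{definition}[$\Transfer$]
An instance of $\Transfer$ consists of oracle access to a transfer system, its parameters $B$ and $\gamma$, a regularizer $(\sigma,w)$, and a number $\delta>0$. The instance has \emph{size} $L$ if $L\ge\max\{n,L_0\}$, the numbers $B,\gamma,\sigma,\delta$ lie in $[2^{-L},2^L]$, and $\norm{F(0)}_\infty,\norm{w}_\infty\le2^L$. Here $L_0$ is a sufficiently large absolute constant.
\end{definition}

\section{The Transfer Theorem}\label{sec:transfer}

This section proves the following.

\begin{restatetwo}
There are an absolute constant $c$ and a deterministic algorithm that, given an instance of $\Transfer$ of size $L$, runs in time $L^{O(1)}$ and returns $x\in\K$ with
\[
\delta/4\le\Lambda(x)\le2\delta\qquad\text{and}\qquad\gap_S(x),\ \gap_T(x)\le L^c\delta .
\]
\end{restatetwo}

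We first describe the plan. The algorithm controls only $x_T$. For each choice of $x_T$, a \emph{sampler} supplies a part $x_S$ with small gap. Then $x_T\mapsto F(x)_T$ behaves like the residual of an $\ell_1$-nonexpansive map on a cube, up to errors proportional to the loss and to $\delta$ (Section~\ref{sec:compare}). We work with distributions over transfers. Individual points may have a large loss, but the mean loss stays below $2\delta$, so the mean error is small. This allows us to locate a solution of the regularized problem to within $L^{O(1)}\delta/\sigma$ (Sections~\ref{sec:clouds}--\ref{sec:locate}). Doubling $\sigma$ repeatedly shrinks this radius, at an additive cost of $L^{O(1)}\delta$ in the gaps each time (Section~\ref{sec:double}). Finally, a sampler is trivial when $|S|=1$, and the algorithm for that case yields a sampler in general (Section~\ref{sec:sampler}).

\subsection{Comparing two transfers}\label{sec:compare}

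For every $y\in\R^T_{\ge0}$ there is an $x\in\K$ with $x_T=y$ and $\gap_S(x)=0$. Indeed, write $x_S=y(T)\,p$ with $p$ a probability vector, and apply Kakutani's theorem to the correspondence that sends $p$ to the probability vectors supported on the maximizers of $G_k(x)$ over $k\in S$.

\begin{lemma}\label{lem:compare}
Let $e>0$, and let $x,x'\in\K$ satisfy $\gap_S(x),\gap_S(x')\le e$.
\begin{enumerate}
\item[(a)] If $H\subseteq T$ separates $x_T$ from $x'_T$, then $\big(F(x)-F(x')\big)(H)\le\Lambda(x')+ne$.
\item[(b)] If $x_T\ge x'_T$ and $\sigma\big(\ell(x)-\ell(x')\big)>n\big(2e+\Lambda(x)\big)$, then $x\ge x'$.
\item[(c)] $\norm{x_S-x'_S}_1\le\norm{x_T-x'_T}_1+4n\big(2e+\Lambda(x)+\Lambda(x')\big)/\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $D=F(x)-F(x')$, $\alpha=x-x'$, $d=\Lambda(x)-\Lambda(x')$ and $b=\max_{k\in S}G_k(x)-\max_{k\in S}G_k(x')$. By (T1), $D(S)=D(T)=-d$. Let $P=\{k\in S:\alpha_k>0\}$ and $N=\{k\in S:\alpha_k<0\}$. Since $x_k>0$ on $P$ and $x'_k>0$ on $N$, the bounds on the gaps give
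\begin{equation}\label{eq:PN}
D_k\ge b-e+\sigma\alpha_k\quad(k\in P),\qquad\qquad D_k\le b+e\quad(k\in N).
\end{equation}

\emph{(a)} If $b\ge0$, then $D(P)\ge-ne$, and (T2) for $H\cup P$ gives $D(H)\le-d+ne\le\Lambda(x')+ne$. If $b<0$, then $D(N)\le ne$. Now (T2) for $H\cup(S\setminus N)$ reads $D(H)-d-D(N)\le-d$, so $D(H)\le ne$.

\emph{(b)} Suppose that $N\ne\emptyset$. Applying (T2) to $(S\setminus N)\cup T$ gives $D(S\setminus N)\le0$, and hence $D(N)\ge-d\ge-\Lambda(x)$. So some $k\in N$ has $D_k\ge-\Lambda(x)$, and \eqref{eq:PN} yields $b\ge-e-\Lambda(x)$. Applying (T2) to $P\cup T$ gives $D(P)\le0$. By \eqref{eq:PN} again,
\[
\sigma\big(\ell(x)-\ell(x')\big)\le\sigma\alpha(P)\le|P|(e-b)\le n\big(2e+\Lambda(x)\big),
\]
contrary to the hypothesis.

\emph{(c)} Let $m_0=n(2e+\Lambda(x)+\Lambda(x'))/\sigma$, and let $y$ be the coordinatewise minimum of $x_T$ and $x'_T$. If $y(T)\le2m_0$, set $x^\circ=0$. Otherwise scale $y$ down to total $y(T)-2m_0$ and complete it to a transfer $x^\circ$ with $\gap_S(x^\circ)=0$. In both cases $x^\circ\le x$ and $x^\circ\le x'$, where the second case uses (b). Therefore
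\[
\norm{x_S-x'_S}_1\le\ell(x)+\ell(x')-2\ell(x^\circ)\le\ell(x)+\ell(x')-2y(T)+4m_0=\norm{x_T-x'_T}_1+4m_0.\qedhere
\]
\end{proof}

\subsection{Samples and clouds}\label{sec:clouds}

The algorithm will use regularizers $(\sigma_j,w_j)$ for $0\le j\le J:=4L$, where $\sigma_j=2^j\sigma$ and $\norm{w_j}_\infty\le\norm{w}_\infty+nR$. The constants below are shared by all of them:
\[
R=\frac{2\delta}{\gamma},\qquad W=\norm{F(0)}_\infty+2nRB+\sigma_J\big(\norm{w}_\infty+2nR\big),\qquad\kappa=\frac{2(W+\delta)}{\delta}.
\]
Each regularized field satisfies $\norm{G(x)}_\infty\le W$ whenever $x\in\K$ and $x_T\in[0,R]^T$. Let $h$ be the largest number of the form $R/2^i$, $i\ge0$, that is at most $\delta/(8n\kappa(B+\sigma_J))$. The \emph{grid} is $\{0,h,2h,\dots,R\}$. Both $\log\kappa$ and $\log(R/h)$ are $O(L)$. Until the end of Section~\ref{sec:locate} we fix one of these regularizers and write it as $(\sigma,w)$.

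\begin{definition}[Sample]
Let $E\ge\delta$. An \emph{$E$-sample at $y\in\R^T_{\ge0}$} is a pair $(x,\lambda)$, with $x\in\K$ and $x_T=y$, of one of two kinds.
\begin{itemize}
\item \emph{Regular:} $\lambda=\Lambda(x)$ and $\gap_S(x)\le E$.
\item \emph{Overflow:} $\lambda\ge\max\{\Lambda(x),2\delta\}$ and $\gap_S(x)\le E\lambda/\delta$. In addition, there is a \emph{witness} $x''\in\K$ with $x''_T\le y$, $\gap_S(x'')\le E$ and $\Lambda(x'')>2\delta$.
\end{itemize}
An \emph{$E$-sampler} is a procedure that returns an $E$-sample at any given $y\in[0,R]^T$, and returns $(0,0)$ at $y=0$.
\end{definition}

Samples of both kinds satisfy
\begin{equation}\label{eq:sample}
\Lambda(x)\le\lambda\qquad\text{and}\qquad\gap_S(x)\le E(1+\lambda/\delta).
\end{equation}
For a finitely supported distribution $\mu$ on samples, we write $\bar x$, $\bar\lambda$, $\bar F$ and $\bar G$ for the means of $x$, $\lambda$, $F(x)$ and $G(x)$.

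\begin{definition}[Cloud]\label{def:cloud}
A finitely supported distribution on $E$-samples is an \emph{$E$-cloud} if $\bar\lambda\le2\delta$ and the number $\beta=\kappa(\bar\lambda-\delta)$ satisfies, for all $k\in T$,
\[
\bar G_k\le\beta+E,\qquad\text{and}\qquad\bar G_k\ge\beta-E\ \text{ if }\bar x_k>0 .
\]
A transfer $z$ is an \emph{$E$-solution} if $\gap_S(z)\le E$ and the point mass at $(z,\Lambda(z))$ is an $E$-cloud.
\end{definition}

Tying the common value $\beta$ to the loss is what holds the loss near $\delta$.

\begin{lemma}\label{lem:exists}
There is a $\delta$-solution $z$ whose coordinates in $T$ lie on the grid, and it has $\Lambda(z)\ge\delta/2$.
\end{lemma}

\begin{proof}
For $y\in[0,R]^T$ and a probability vector $p$ on $S$, let $x=(y(T)p,y)$ and $\beta=\kappa(\Lambda(x)-\delta)$. Send $(y,p)$ to the set of pairs $(y',p')$ that maximize $\sum_{k\in T}y'_k(G_k(x)-\beta)+\sum_{k\in S}p'_kG_k(x)$. Kakutani's theorem gives a fixed point. There $\gap_S(x)=0$, and for $k\in T$ we have $G_k(x)\ge\beta$ if $y_k>0$ and $G_k(x)\le\beta$ if $y_k<R$.

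We cannot have $y=0$, since then $\beta=-\kappa\delta<-W$. So $\beta\le W$, which gives $\Lambda(x)\le3\delta/2$. By (T3), every $y_k$ is less than $R$, so $G_k(x)\le\beta$ for all $k\in T$.

Round $y$ down to the grid and keep $p$. The resulting $z$ is within $2nh$ of $x$, and its support is no larger. By the choice of $h$, each of $G_k$, $\Lambda$ and $\beta$ changes by at most $\delta/4$. So $z$ is a $\delta$-solution. Finally, $\kappa(\Lambda(z)-\delta)\ge G_k(z)-\delta\ge-W-\delta$ for $k\in T$, that is, $\Lambda(z)\ge\delta/2$.
\end{proof}

We say that $\mu$ \emph{straddles} $(k,t)$ if its support contains a sample with $x_k<t$ and a sample with $x_k>t$.

\begin{lemma}\label{lem:stable}
Let $z$ be an $E$-solution, let $\mu$ be an $E$-cloud, and let $5nE\le\sigma m\le6nE$. Suppose that $\mu$ straddles none of $(k,z_k)$, $(k,z_k-m)$ and $(k,z_k+m)$ for $k\in T$. Then $\norm{\bar x-z}_1\le108n^2E/\sigma$.
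\end{lemma}

\begin{proof}
Let $\alpha=\bar x-z$, $\beta=\kappa(\bar\lambda-\delta)$ and $\beta^*=\kappa(\Lambda(z)-\delta)$. Let $H=\{k\in T:\alpha_k>0\}$ and $H'=\{k\in T:\alpha_k<0\}$. As no $(k,z_k)$ is straddled, for every sample in the support, $H$ separates $x_T$ from $z_T$ and $H'$ separates $z_T$ from $x_T$. We apply Lemma~\ref{lem:compare}(a) with $e=E(1+\lambda/\delta)$, whose mean is at most $3E$. This shows that $(\bar F-F(z))(H)$ and $(F(z)-\bar F)(H')$ are both at most $2\delta+3nE\le5nE$.

For $k\in H$ we have $\bar x_k>0$, so $\bar F_k-F_k(z)\ge\beta-\beta^*-2E+\sigma\alpha_k$. For $k\in H'$ we have $z_k>0$, and the symmetric bound holds. Hence
\begin{equation}\label{eq:twosums}
\sum_{k\in H}\big(\sigma|\alpha_k|+\beta-\beta^*\big)\le7nE,\qquad\qquad\sum_{k\in H'}\big(\sigma|\alpha_k|+\beta^*-\beta\big)\le7nE .
\end{equation}
We claim that $\norm{\alpha_T}_1\le5nm$, and consider three cases.

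\head{Case 1: $|\beta-\beta^*|\le7nE$.} Adding the inequalities in \eqref{eq:twosums} gives $\sigma\norm{\alpha_T}_1\le21n^2E\le5n\sigma m$.

\head{Case 2: $\beta>\beta^*+7nE$.} Then $H=\emptyset$, so every sample has $x_T\le z_T$. Suppose that $\alpha_k<-m$ for some $k\in T$. Since $(k,z_k-m)$ is not straddled, every sample has $\ell(x)\le\ell(z)-m$. Note that $\sigma m>n(2E+2\delta)$, so Lemma~\ref{lem:compare}(b) applies with $z$ as the larger point. No sample is an overflow sample, because its witness would satisfy $x''\le z$ and hence $\Lambda(x'')\le2\delta$. Every regular sample satisfies $x\le z$, so $\lambda\le\Lambda(z)$. Thus $\beta\le\beta^*$, a contradiction. So $|\alpha_k|\le m$ for all $k\in T$.

\head{Case 3: $\beta<\beta^*-7nE$.} Then $H'=\emptyset$, so every sample has $x_T\ge z_T$. Suppose that $\alpha_k>m$ for some $k\in T$. Then every sample has $\ell(x)\ge\ell(z)+m$. A sample with $\lambda<\Lambda(z)\le2\delta$ would be regular, and Lemma~\ref{lem:compare}(b) would give $x\ge z$, contradicting the monotonicity of the loss. So $\lambda\ge\Lambda(z)$ for all samples and $\beta\ge\beta^*$, again a contradiction. So $|\alpha_k|\le m$ for all $k\in T$.

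\medskip
This proves the claim. Since no $(k,z_k)$ is straddled, the mean of $\norm{x_T-z_T}_1$ equals $\norm{\alpha_T}_1$. Averaging Lemma~\ref{lem:compare}(c) gives $\norm{\alpha_S}_1\le5nm+40nE/\sigma\le5nm+8m$. In total, $\norm{\alpha}_1\le18nm\le108n^2E/\sigma$.
\end{proof}

A point mass straddles nothing. In particular, any two $E$-solutions are within $108n^2E/\sigma$ of each other.

\subsection{Computing a cloud inside one cell}\label{sec:cell}

Suppose that for each $k\in T$ the segment $[0,R]$ is cut into closed intervals, with at most $13n^2$ intervals in total. A \emph{cell} is a product of one interval for each $k\in T$.

\begin{lemma}\label{lem:cell}
Given an $E$-sampler, one can compute a cell and an $E'$-cloud whose samples all have $x_T$ in that cell, where $E'=O(n^4L)\cdot E$. This takes $L^{O(1)}$ time and sampler calls.
\end{lemma}

\begin{proof}
We maintain a cell, a distribution $\mu$ on samples at its vertices, and a vector $q\in\R^T$ that approximates $\bar G_T$. Let $\beta=\max_kq_k$, and call the coordinates in $\A=\{k:q_k=\beta\}$ \emph{active}. We start in the cell containing $0$, with the point mass at the sample $(0,0)$ and with $q=G(0)_T$.

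For $i\in T$, the \emph{rear mass} $p_i$ is the probability that $x_i$ is the lower endpoint of its interval. Let $\mu^i$ be obtained from $\mu$ by replacing each sample with this property by a new sample, taken at the vertex that has the upper endpoint in coordinate $i$ and is otherwise the same. Let $\bar\lambda^i$ be the mean of $\lambda$ under $\mu^i$. Let $D^i\in\R^T$ be the change in $\bar G_T$ from $\mu$ to $\mu^i$, and define a corrected version of it by
\[
\tilde D^i_k=(D^i_k)^+\quad(k\ne i),\qquad\qquad\tilde D^i_i=\min\Big\{D^i_i,\,-\sum_{k\ne i}\tilde D^i_k\Big\}-\delta .
\]

\head{The algorithm.} Each step moves the pair $(\mu,q)$ along a line segment. We halt at the first moment at which $\bar\lambda=\delta+\beta/\kappa$, which may be in the middle of a step.
\begin{itemize}
\item \emph{Flush.} If $p_i\le1/\kappa$ for some $i$, move from $(\mu,q)$ to $(\mu^i,q)$. Then replace the interval of $i$ by the next one, so that $p_i=1$.
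\item \emph{Push.} Otherwise, find a probability vector $s$ on $\A$ and a number $d>0$ with $\sum_{i\in\A}s_i\tilde D^i_k=-d$ for all $k\in\A$. Move from $(\mu,q)$ towards $\big(\sum_is_i\mu^i,\ q+\sum_is_i\tilde D^i\big)$. End the step early if a new coordinate becomes active.
\end{itemize}
After each step we use Carath\'eodory's theorem to reduce the support to at most $2n+2$ samples, preserving $\bar x_T$, $\bar G_T$ and $\bar\lambda$. This also preserves every $p_i$.

\head{Correctness.} The matrix $Q=(-\tilde D^i_k)_{k,i\in\A}$ has a positive diagonal, has nonpositive entries elsewhere, and is strictly diagonally dominant by columns. So $Q^{-1}$ exists and is nonnegative, and we take $s$ proportional to $Q^{-1}\one$.

A push lowers all active coordinates of $q$ at the same rate. So $\A$ never shrinks and $\beta$ never increases. Only active coordinates are pushed. A flushed coordinate has $\bar x_i>0$ already, because $p_i<1$. By induction, $\bar x_k>0$ implies $k\in\A$.

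At the start $\bar\lambda=0<\delta+\beta/\kappa$. Since $\beta\le W$, we have $\bar\lambda\le3\delta/2$ up to the moment we halt. A flush cannot be completed in the last interval of an axis, since all samples would then have $x_i=R$, and (T3) would give $\bar\lambda\ge2\delta$.

Next we bound the drift of $q-\bar G_T$ in the $\ell_\infty$-norm. A flush changes it by at most $2W/\kappa\le\delta$. For a push, consider a sample $(x,\lambda)$ that is replaced by $(x',\lambda')$ in $\mu^i$. Every $H\subseteq T$ containing $i$ separates $x'_T$ from $x_T$, and every $\{k\}$ with $k\ne i$ separates $x_T$ from $x'_T$. On $T$, the regularizer only lowers coordinate $i$ in passing from $x$ to $x'$. By Lemma~\ref{lem:compare}(a) and \eqref{eq:sample}, both $(G(x')-G(x))(H)$ and $G_k(x)-G_k(x')$ are at most $nE(1+2(\lambda+\lambda')/\delta)$. Summing over the replaced samples with their probabilities gives
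\[
D^i_i+\sum_{k\ne i}(D^i_k)^+\le\epsilon_i\quad\text{and}\quad D^i_k\ge-\epsilon_i\ \ (k\ne i),\qquad\text{where }\epsilon_i=nE\Big(1+\frac{2(\bar\lambda+\bar\lambda^i)}{\delta}\Big).
\]
So $\|\tilde D^i-D^i\|_\infty\le\epsilon_i+\delta$. Suppose that the push covers a fraction $t\le1$ of its segment. Then $t\sum_is_i\bar\lambda^i$ is at most the new mean of $\lambda$, which is below $2\delta$. The drift in this step is therefore at most $t\sum_is_i(\epsilon_i+\delta)\le9nE+\delta\le10nE$.

\head{Number of steps.} At most $n$ pushes end early. A complete push multiplies each active $p_i$ by $1-s_i$, and some $s_i$ is at least $1/n$. Charge the push to the current interval of such an $i$. A rear mass never increases while its interval stays the same. So each interval is charged for at most $n\ln\kappa+1$ pushes, and it is flushed at most once. The algorithm thus halts within $O(n^3L)$ steps.

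When it halts, $\beta=\kappa(\bar\lambda-\delta)$ and $\norm{q-\bar G_T}_\infty\le O(n^4L)\cdot E$. Moreover $q_k\le\beta$, with equality whenever $\bar x_k>0$. These are the conditions of Definition~\ref{def:cloud}.
\end{proof}

\subsection{Locating a solution}\label{sec:locate}

\begin{lemma}\label{lem:locate}
Let $z$ be the $\delta$-solution of Lemma~\ref{lem:exists}. Given an $E$-sampler, one can compute $\hat z\in[0,nR]^{S\cup T}$ with $\norm{\hat z-z}_\infty\le O(n^6L)\cdot E/\sigma$, using $L^{O(1)}$ time and sampler calls.
\end{lemma}

\begin{proof}
A \emph{label} is a pair $(k,t)$ with $k\in T$ and $t$ on the grid. Every label starts with weight $1$. Let $\Omega$ denote the current total weight and $\Omega_0=2^{O(L)}$ the initial one. We run $r=25n\lceil\log_2\Omega_0\rceil$ rounds, each as follows.
\begin{enumerate}
\item Cut each axis at grid points, from left to right. Make each interval as long as possible, subject to the labels in its interior having weight at most $\Omega/(12n^2)$. Except for the last interval of an axis, the interior together with the right endpoint has weight more than $\Omega/(12n^2)$. So there are at most $13n^2$ intervals.
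\item Compute a cell and an $E'$-cloud by Lemma~\ref{lem:cell}, and record its mean $\bar x$.
\item For each $k\in T$, double the weights of the labels in the interior of the cell's $k$-th interval.
\end{enumerate}
We output the coordinatewise median of the recorded means. On each axis the weights are piecewise constant with $O(r)$ pieces, so the cuts can be found by binary search in time $L^{O(1)}$.

Since $h\le\delta/\sigma$, there is a multiple $m$ of $h$ with $5nE'\le\sigma m\le6nE'$. Call a label \emph{critical} if it has the form $(k,z_k)$ or $(k,z_k\pm m)$. Call a round \emph{bad} if it doubles a critical label. In any other round the cloud straddles none of the pairs in Lemma~\ref{lem:stable}, so $\norm{\bar x-z}_1\le108n^2E'/\sigma$.

There are at most $3n$ critical labels, and each round multiplies $\Omega$ by at most $1+1/(12n)$. If $b$ rounds are bad, then $2^{b/(3n)}\le\Omega_0e^{r/(12n)}$. This gives $b\le3n\log_2\Omega_0+r/(4\ln2)<r/2$. So a strict majority of the recorded means are within $108n^2E'/\sigma$ of $z$, and each coordinate of the median is as well.
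\end{proof}

\subsection{Doubling the regularizer}\label{sec:double}

\begin{proposition}\label{prop:outer}
Suppose that, for each regularizer $(\sigma_j,w_j)$ as in Section~\ref{sec:clouds}, we have an $E$-sampler with $E=L^{O(1)}\delta$ and running time $L^{O(1)}$. Then in time $L^{O(1)}$ we can find $x\in\K$ with $\delta/4\le\Lambda(x)\le2\delta$ whose two gaps, for the input regularizer $(\sigma,w)$, are at most $L^{O(1)}\delta$.
\end{proposition}

\begin{proof}
Let $w_0=w$, and let $G^j$ be the field regularized by $(\sigma_j,w_j)$. For $j=0,\dots,J$, let $z^j$ be the $\delta$-solution for $G^j$ given by Lemma~\ref{lem:exists}. Use Lemma~\ref{lem:locate} to compute $\hat z^j$ with
\[
\norm{\hat z^j-z^j}_\infty\le K\delta/\sigma_j,\qquad\text{where }1\le K=L^{O(1)},
\]
and set $w_{j+1}=(w_j+\hat z^j)/2$. This respects the bound on $\norm{w_j}_\infty$, and it gives
\begin{equation}\label{eq:next}
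G^{j+1}(x)=G^j(x)-\sigma_j(x-\hat z^j).
\end{equation}

At $x=z^j$ the last term has $\ell_\infty$-norm at most $K\delta$. So $z^j$ is a $3K\delta$-solution for $G^{j+1}$, and so is $z^{j+1}$. Lemma~\ref{lem:stable} yields $\norm{z^{j+1}-z^j}_1\le162n^2K\delta/\sigma_j$. Summing a geometric series, we get $\sigma_j\norm{z^J-\hat z^j}_\infty\le325n^2K\delta$ for every $j\le J$. By \eqref{eq:next},
\[
\norm{G^0(z^J)-G^J(z^J)}_\infty\le325n^2KJ\delta .
\]
Both gaps of $z^J$ for $G^J$ are at most $2\delta$. Its gaps for $G^0$ are therefore $L^{O(1)}\delta$. Also $\delta/2\le\Lambda(z^J)\le2\delta$.

It remains to turn $\hat z^J$ into a transfer. Let $\rho=K\delta/\sigma_J$ and $u=(\hat z^J-\rho\one)^+$, so that $z^J-2\rho\one\le u\le z^J$. Scale down the side of $u$ with the larger sum until the two sums agree, and call the result $x$. Then $x\in\K$, $x\le z^J$ and $\norm{x-z^J}_1\le4n\rho$. As $J=4L$ and $L\ge L_0$, we have $4n\rho(B+\sigma)\le\delta/4$. So $G^0$ and $\Lambda$ differ by at most $\delta/4$ between $x$ and $z^J$. The support of $x$ is contained in that of $z^J$, so each gap grows by at most $\delta/2$. Finally, $\Lambda(x)\le2\delta$ by monotonicity.
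\end{proof}

\subsection{The sampler}\label{sec:sampler}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
If $|S|=1$, then $x_T$ determines $x$ and $\gap_S$ vanishes. Returning $(x,\Lambda(x))$ is a $\delta$-sampler, so Proposition~\ref{prop:outer} proves the theorem in this case. By symmetry, the theorem holds whenever one side is a singleton. We use this to build a sampler for a general system and one of its regularizers, which we again write as $(\sigma,w)$. Let $y\in[0,R]^T$ be nonzero.

\head{An auxiliary system.} We merge $T$ into a single coordinate $*$ that moves along the ray through $y$, and we add a steep artificial loss beyond $y$. A transfer for the sides $S$ and $\{*\}$ is determined by a vector $a\in\R^S_{\ge0}$. Put
\[
\xi(a)=\Big(a,\ \frac{a(S)}{y(T)}\,y\Big)\in\K,\qquad\Pi(a)=M\big(a(S)-y(T)\big)^+,\qquad M=4(B+\sigma),
\]
and define
\[
F'_k(a)=F_k(\xi(a))-\frac{\Pi(a)}{|S|}\ \ (k\in S),\qquad F'_*(a)=F(\xi(a))(T)-\Pi(a),\qquad\Lambda'(a)=\Lambda(\xi(a))+\Pi(a).
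\]
The map $F'$ is $(B+2M)$-Lipschitz, and (T1) and (T3) are immediate. For (T2), let $H$ separate the transfer given by $a$ from the one given by $a'$. Replacing $*$ by $T$ gives a set that separates $\xi(a)$ from $\xi(a')$, so the terms coming from $F$ satisfy (T2). The remaining terms contribute $-\tau(\Pi(a)-\Pi(a'))$ to its left side and $-(\Pi(a)-\Pi(a'))$ to its right side. If $*\in H$, then $\tau\ge1$ and $\Pi(a)\ge\Pi(a')$. Otherwise $\tau\le1$ and $\Pi(a)\le\Pi(a')$. In both cases the inequality is preserved.

We regularize $F'$ by $\sigma$ and $w_S$, with $w_*=0$. Since $\Pi$ shifts all coordinates of $S$ equally, the gap of $a$ on $S$ equals $\gap_S(\xi(a))$.

\head{The procedure.} For $\delta'=9\delta,18\delta,36\delta,\dots$, solve the auxiliary instance with parameter $\delta'$ by the singleton case. This gives a vector $a$ with
\[
\delta'/4\le\Lambda'(a)\le2\delta'\qquad\text{and}\qquad\gap_S(\xi(a))\le K_1\delta'.
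\]
We reject $a$ if $a(S)<y(T)$, and accept it otherwise. After a rejection, $\Pi(a)=0$ and $\delta'/4\le\Lambda(\xi(a))\le2nRB$. So there are $O(L)$ attempts, all of size $O(L)$, and we may take $K_1=L^{O(1)}$.

When $a$ is accepted, let $x$ be $\xi(a)$ scaled down to level $y(T)$, so that $x_T=y$. From $\Pi(a)\le2\delta'$ we get $\norm{x-\xi(a)}_1\le4\delta'/M$. Hence $\gap_S(x)\le(K_1+2)\delta'$, and $\Lambda(x)\le2\delta'$ by monotonicity.

Let $E=9(K_1+2)\delta$. If the first attempt was accepted, we return $(x,\Lambda(x))$, which is a regular $E$-sample. Otherwise we return $(x,2\delta')$. This is an overflow $E$-sample, with the point $\xi(a)$ of the first attempt as its witness: that point lies below $y$ on $T$, has gap at most $E$, and has loss at least $9\delta/4$.

We have an $E$-sampler with $E=L^{O(1)}\delta$ and running time $L^{O(1)}$. A second application of Proposition~\ref{prop:outer} completes the proof.
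\end{proof}

\section{Fixed Points on the Simplex}\label{sec:simplex}

We now derive the main result from the transfer theorem.

\begin{restateone}
There is a deterministic algorithm for $\Simplex(\eps,n)$ with query and time complexity $\operatorname{poly}(n,\log(1/\eps))$.
\end{restateone}

We assume that $n\ge2$ and $\eps\le1$.

\subsection{Removing the boundary}

Let $r(x)=f(x)-x$. This map is $2$-Lipschitz and its coordinates sum to zero. If $H$ separates $x$ from $x'$ in $\Delta_n$, then
\begin{equation}\label{eq:dissip}
\big(r(x)-r(x')\big)(H)\le\tfrac12\norm{f(x)-f(x')}_1-\tfrac12\norm{x-x'}_1\le0 .
\end{equation}
Although $f$ cannot be extended by a retraction, this inequality extends to the hyperplane $Y=\{y\in\R^n:\sum_ky_k=1\}$. For $y\in Y$, define
\[
\pi(y)=\frac{y^+}{\norm{y^+}_1},\qquad g_0(y)=r(\pi(y))+4n\Big(y^--\frac{\norm{y^-}_1}{n}\one\Big),\qquad g(y)=g_0(y)-\gamma\Big(y-\frac{\one}{n}\Big),
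\]
where $\gamma=\eps/6$. Since $\norm{y^+}_1\ge1$, the map $\pi$ is $2$-Lipschitz. So $g$ is $13n$-Lipschitz. Its coordinates sum to zero, and evaluating it takes one query to $f$.

\begin{lemma}\label{lem:extend}
\begin{enumerate}
\item[(a)] If $H$ separates $y$ from $y'$ in $Y$, then $\big(g(y)-g(y')\big)(H)\le-\gamma\,(y-y')(H)\le0$.
\item[(b)] If $\norm{g(y)}_1\le\eps/(6n^2)$, then $\pi(y)$ is an $\eps$-fixed point of $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{(a)} We can go from $y'$ to $y$ by finitely many moves $t(e_i-e_j)$, with $t>0$, $i\in H$ and $j\notin H$, during each of which no coordinate changes sign. It suffices to show that no such move increases $g_0(\cdot)(H)$.

If coordinates $i$ and $j$ are both nonnegative during the move, then $y^-$ is unchanged and $\pi(y)$ moves by a positive multiple of $e_i-e_j$. So \eqref{eq:dissip} applies.

Otherwise, the second term of $g_0$, summed over $H$, drops by $4nt(1-|H|/n)$ if coordinate $i$ is negative, and by $4nt|H|/n$ if coordinate $j$ is negative. In all, it drops by at least $4t$. Meanwhile $r(\pi(y))$ changes by a vector of sum zero and norm at most $8t$, so its sum over $H$ rises by at most $4t$.

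\emph{(b)} Let $V=\norm{g(y)}_1$. If $y^-\ne0$, let $k$ maximize $y^-_k$. Then $\pi(y)_k=0$, so $r_k(\pi(y))\ge0$. Some coordinate of $y$ is positive, so $\norm{y^-}_1\le(n-1)y^-_k$. Hence $g_k(y)\ge4y^-_k$. In all cases, then, $\norm{y^-}_1\le nV/4$ and $\norm{y-\one/n}_1\le3$. Therefore
\[
\norm{r(\pi(y))}_1\le V+8n\norm{y^-}_1+3\gamma\le3n^2V+\eps/2\le\eps.\qedhere
\]
\end{proof}

\subsection{Reducing the residual}

Let $y\in Y$ have $g(y)\ne0$. Put $S=\{k:g_k(y)\ge0\}$ and $T=\{k:g_k(y)<0\}$, both of which are nonempty. For $x\in\K$, define
\[
y(x)=y+(x_S,-x_T),\qquad F(x)=\big(g(y(x))_S,\ -g(y(x))_T\big).
\]

\begin{lemma}\label{lem:system}
$F$ is a transfer system with parameters $B=13n$ and $\gamma$.
\end{lemma}

\begin{proof}
The coordinates of $g$ sum to zero, so $F(x)(S)=F(x)(T)$. This gives (T1). Suppose that $H$ separates $x$ from $x'$, and let $D=F(x)-F(x')$. Then $(H\cap S)\cup(T\setminus H)$ separates $y(x)$ from $y(x')$. Lemma~\ref{lem:extend}(a) gives $D(H\cap S)\le D(T\setminus H)$. So $D(H)\le D(T)=\Lambda(x')-\Lambda(x)$, which is (T2). Finally, $S$ separates $y(x)$ from $y$, and the same lemma gives (T3).
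\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L=\lceil C(n+\log(1/\eps))\rceil$ for a large absolute constant $C$, and let $K=L^c$ with $c$ from Theorem~\ref{thm:transfer}.

\head{The algorithm.} Start at $y=\one/n$, where $\norm{g(y)}_1\le2$. While $\norm{g(y)}_1>\eps/(6n^2)$, run the following \emph{epoch}. Set
\[
V=\norm{g(y)}_1,\qquad\theta=\frac{V}{8n},\qquad\delta=\frac{\theta}{K+3}.
\]
As long as $\norm{g(y)}_1>V/2$, apply Theorem~\ref{thm:transfer} to the system of Lemma~\ref{lem:system} with this $\delta$ and the regularizer $(\gamma/2,0)$. Replace $y$ by $y(x)$, where $x$ is the transfer returned. After the last epoch, output $\pi(y)$.

\head{Correctness.} The output is an $\eps$-fixed point by Lemma~\ref{lem:extend}(b). To show that each epoch ends, we use the potential
\[
\Psi(y)=\sum_k\varphi\big(g_k(y)\big),\qquad\text{where }\varphi(t)=|t|+(|t|-\theta)^+ .
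\]
The function $\varphi$ is even and convex. We have $\norm{g(y)}_1\le\Psi(y)$ always, and $\Psi(y)\le2V$ at the start of the epoch. We show that each call lowers $\Psi$ by at least $\delta/4$. It follows inductively that $\norm{g(y)}_1\le2V$ throughout the epoch, so every call is an instance of size $L$.

Let $x$ be the transfer returned by a call, and let $D=F(x)-F(0)$. By (T1) and (T2),
\begin{equation}\label{eq:moved}
D(S\cup T)=-2\Lambda(x),\qquad\text{and}\qquad D(H)\le-\Lambda(x)\ \text{ for every $H$ containing the support of $x$.}
\end{equation}

First let $x_k>0$. By (T3), $\ell(x)\le2\delta/\gamma$, so the regularizer changes each coordinate of $F(x)$ by an amount between $-\delta$ and $0$. Hence $F_k(x)$ is within $(K+1)\delta$ of the largest coordinate of $F(x)$ on its side. The coordinates on that side sum to $\norm{g(y)}_1/2-\Lambda(x)\ge V/4-2\delta$. So
\[
F_k(x)\ge\frac{V}{4n}-(K+3)\delta=\theta .
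\]

Next let $x_k=0$. Taking $H$ to be all coordinates but $k$ in \eqref{eq:moved} gives $D_k\ge-\Lambda(x)$. Since $F_k(0)\ge0$, we get $F_k(x)\ge-2\delta>-\theta$.

Now put $H_1=\{k:F_k(x)\ge0\}$ and $H_2=\{k:F_k(x)\ge\theta\}$. Both sets contain the support of $x$. Let $u_k$ be $2$ on $H_2$, $1$ on $H_1\setminus H_2$, and $-1$ elsewhere. As every $F_k(x)$ exceeds $-\theta$, the number $u_k$ is a subgradient of $\varphi$ at $F_k(x)$. By convexity and \eqref{eq:moved},
\[
\Psi(y(x))-\Psi(y)\le\sum_ku_kD_k=-D(S\cup T)+2D(H_1)+D(H_2)\le-\Lambda(x)\le-\delta/4 .
\]

\head{Query complexity and time complexity.} An epoch makes at most $8V/\delta=64n(K+3)$ calls and halves $\norm{g(y)}_1$. So there are $O(\log(n/\eps))$ epochs. Each call takes $L^{O(1)}$ time and evaluations of $g$. The total is $\operatorname{poly}(n,\log(1/\eps))$.
\end{proof}

\section*{AI disclosure}
This paper was written by an AI system. Its proofs have not been machine-checked.

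\begin{thebibliography}{HLSW25}

\bibitem[All18]{All18}
Z.~Allen-Zhu. How to make the gradients small stochastically: Even faster convex and nonconvex SGD. In \emph{NeurIPS}, 2018.

\bibitem[But14]{But14}
O.~A. Butkovsky. On ergodic properties of nonlinear Markov chains and stochastic McKean--Vlasov equations. \emph{Theory of Probability and Its Applications}, 58(4), 2014.

\bibitem[CD26]{CD26}
F.~Chen and C.~Daskalakis. Computing fixed points of $\ell_1$-contractions in polynomial time. arXiv:2612.23939, 2026.

\bibitem[Cla95]{Cla95}
K.~L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{Journal of the ACM}, 42(2), 1995.

\bibitem[CLY25]{CLY25}
X.~Chen, Y.~Li, and M.~Yannakakis. Computing a fixed point of contraction maps in polynomial queries. \emph{Journal of the ACM}, 72(4), 2025.

\bibitem[CLY26a]{CLY26a}
X.~Chen, Y.~Li, and M.~Yannakakis. Quadratic speedup for computing contraction fixed points. arXiv:2602.10296, 2026.

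\bibitem[CLY26b]{CLY26b}
X.~Chen, Y.~Li, and M.~Yannakakis. A decomposition theorem and a simple algorithm for contraction fixed points. arXiv:2611.01302, 2026.

\bibitem[DFZ26]{DFZ26}
C.~Daskalakis, G.~Farina, and B.~H. Zhang. Polynomial-time computation of $\ell_p$-contraction fixed points for even $p$. arXiv:2607.23863, 2026.

\bibitem[FH26]{FH26}
A.~Feodorov and S.~Haslebacher. Faster approximate fixed points of $\ell_\infty$-contractions. arXiv:2604.01006, 2026.

\bibitem[FK26]{FK26}
C.~Fan and J.~Kim. Polynomial-time fixed-point computation in every fixed $\ell_p$ norm. arXiv:2612.20066, 2026.

\bibitem[HKS99]{HKS99}
Z.~Huang, L.~Khachiyan, and K.~Sikorski. Approximating fixed points of weakly contracting mappings. \emph{Journal of Complexity}, 15(2), 1999.

\bibitem[HLSW25]{HLSW25}
S.~Haslebacher, J.~Lill, P.~Schnider, and S.~Weber. Query-efficient fixpoints of $\ell_p$-contractions. In \emph{FOCS}, 2025.

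\bibitem[Kol10]{Kol10}
V.~N. Kolokoltsov. \emph{Nonlinear Markov Processes and Kinetic Equations}. Cambridge University Press, 2010.

\bibitem[Ope26]{Ope26}
OpenAI. Strongly polynomial linear programming. Preprint, November 2026. Theorem~8, as cited in~\cite{FK26}.

\bibitem[SF26]{SF26}
A.~Soleymani and G.~Farina. A quasipolynomial algorithm for $\ell_\infty$ contractions. arXiv:2610.30122, 2026.

\bibitem[STW93]{STW93}
K.~Sikorski, C.~W. Tsay, and H.~Wo\'zniakowski. An ellipsoid algorithm for the computation of fixed points. \emph{Journal of Complexity}, 9(1), 1993.

\bibitem[ZAFS24]{ZAFS24}
B.~H. Zhang, I.~Anagnostides, G.~Farina, and T.~Sandholm. Efficient $\Phi$-regret minimization with low-degree swap deviations in extensive-form games. In \emph{NeurIPS}, 2024.

\end{thebibliography}

\end{document}
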